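\documentclass[10pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem*{theo}{\textsc{Theorem}}
\newtheorem*{prop}{\textsc{Proposition}}
\newtheorem*{lem}{\textsc{Lemma}}
\newtheorem*{corA}{\textsc{Corollary 1}}
\newtheorem*{corB}{\textsc{Corollary 2}}
\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\A{\mathbb A}
\def\Ql{\overline{\mathbb Q}_\ell}
\def\IH{\mathrm{IH}}\def\Hc{\mathrm H_{\rm c}}\def\Sh{\mathrm{Sh}}
\def\Lef{\mathrm{Lef}}\def\St{\mathrm{St}}\def\tr{\operatorname{tr}}
\def\cQ{\mathcal Q}\def\cH{\mathcal H}\def\cU{\mathcal U}\def\cF{\mathcal F}

\title[Intersection cohomology of Shimura varieties]{The stable trace formula for the intersection cohomology of Shimura varieties: the case of abelian type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Kottwitz's conjectural formula for the trace of a Hecke operator times a power of Frobenius on the intersection cohomology of a Shimura variety. The result holds for every Shimura datum of abelian type whose centre has the same split rank over $\Q$ and over $\R$, for every algebraic coefficient system, and at every prime of hyperspecial level. It follows that, up to finitely many Euler factors, a power of the corresponding zeta function is a product of automorphic $L$--functions and their inverses.
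\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent{\bf 1.1.} --- In \cite{LW}, Lemaire and Waldspurger finish the proof, begun with M\oe glin in \cite{LMW}, of the twisted fundamental lemma for the whole spherical Hecke algebra in every residue characteristic. One of the problems for which this lemma was designed is the computation of the zeta functions of Shimura varieties. The number of points modulo $p$ is a sum of twisted orbital integrals, and the lemma turns these into stable orbital integrals of spherical functions on endoscopic groups. Following Langlands, Kottwitz \cite[\S10]{K2} conjectured that for the intersection cohomology of the Baily--Borel compactification the outcome is the complete stable trace formula of these groups. We prove this conjecture for Shimura data of abelian type, at every prime of hyperspecial level. We keep Kottwitz's standing hypothesis on the centre, but we do not assume that the derived group is simply connected.

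\vskip2mm
\noindent{\bf 1.2.} --- After modular curves, the first non--compact cases treated were Hilbert modular varieties \cite{BL}, Picard surfaces \cite{LR} and Siegel threefolds \cite{Lau}. Morel proved the conjecture for unitary similitude groups over $\Q$ and for Siegel varieties \cite{M2,M3}, and Zhu proved it for the groups $SO(n,2)$ over $\Q$ \cite{Z}. These authors compute separately the contribution of the boundary and that of the proper Levi subgroups. They then match the two by difficult identities between discrete series constants, which depend on the root system.

For all data of abelian type, Kisin, Shin and Zhu \cite{KSZ} proved a companion formula, relating cohomology with compact support to the elliptic part of the stable trace formula. To extract spectral information from such a formula in the non--compact case, one usually imposes a local condition that removes the other terms, such as a Steinberg component \cite{KS}. To our knowledge, Kottwitz's conjecture was open for the other families of non--compact varieties. We deduce it from \cite{KSZ}, without any identity between discrete series constants and without integral models of compactifications.

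\vskip2mm
\noindent{\bf 1.3.} --- Here is the statement. Let $(G,X)$ be a Shimura datum such that:
\begin{itemize}
\item $(G,X)$ is of abelian type;
\item the maximal $\R$--split subtorus of the centre of $G$ is split over $\Q$.
\end{itemize}
The second condition holds for all data of Hodge type, and whenever $G$ is adjoint. Let $\xi$ be an irreducible algebraic representation of $G$, let $K_p\subset G(\Q_p)$ be hyperspecial, and let $\Phi$ be a geometric Frobenius element at a place of the reflex field above $p$. We prove that for every $f\in C_{\rm c}^\infty(G(\A_{\rm f}^p))$ and every $m\geq1$,
$$
\sum_i(-1)^i\tr\big(\Phi^m\times f\mathbf 1_{K_p}\mid \IH^i(\xi)\big)=\sum_H\iota(G,H)\,S^H(f^Hf^H_{p,m}f^H_\xi).\leqno{(1)}
$$
Here $H$ runs over the elliptic endoscopic data of $G$, and $S^H$ is the stable trace formula; see \ref{hyp} for the other terms. The consequences for zeta functions are drawn in \ref{cons}.

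\vskip2mm
\noindent{\bf 1.4.} --- The proof consists of three reductions. In section 2 we show that it suffices to treat functions $f$ supported, at one prime, on strongly regular elements. For these the geometric side of $S^H$ is simple.

\vskip2mm
\noindent{\bf 1.5.} --- In section 3 we let the coefficient system vary. We define representations $\xi_n$, with $\xi_0=\xi$, by dilating the infinitesimal character. The truncations which define the intersection complex and the discrete series characters are invariant under dilation. Consequently both sides of (1) depend on $n$ in a rigid way. If (1) holds for all large $n$, it holds for $n=0$.

\vskip2mm
\noindent{\bf 1.6.} --- Large $n$ is treated in section 4. At an auxiliary prime, the Satake parameters occurring on either side of (1) stay in a fixed compact set, by unitarity. By \cite{KSZ}, the difference of the two sides consists of boundary terms and Levi terms. Their central exponents tend to infinity with $n$. A Hecke operator separates the two kinds of terms, so the difference is zero.

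\vskip2mm
\noindent{\bf 1.7.} --- Several of the devices used have a history. The regular functions of section 2 go back to Deligne and Casselman \cite{C}, and were used in comparisons of trace formulas by Flicker and by Labesse \cite{La}. The action of the adjoint group is exploited in a similar way in \cite[X]{MW}. The proposition of \ref{formula} is a variant of a formula of Morel \cite{M1,M2}. Continuity of traces in the weight is familiar from the theory of $p$--adic families, see \cite{U}. Multipliers are used to remove Eisenstein terms in, for instance, \cite{BLZZ}.

\section{Reduction to regular test functions}

\subsection{The hypotheses}\label{hyp}
Let $(G,X)$ be as in 1.3, with reflex field $E$ and dimension $d$. Fix a prime $p$, a hyperspecial subgroup $K_p\subset G(\Q_p)$ of volume $1$, and a place $\mathfrak p$ of $E$ above $p$. Let $\Phi\in{\rm Gal}(\overline\Q/E)$ be any geometric Frobenius element at $\mathfrak p$. Fix a prime $\ell\neq p$ and an isomorphism $\Ql\simeq\C$. We write $W$ for the absolute Weyl group of $G$ and $\hat T$ for a maximal torus of $\hat G$. For a reductive $\Q$--group $M$, let $A_M$ be its maximal split central torus and $\mathfrak a_M=X_*(A_M)\otimes\R$. At each place, $\mathsf H_M$ is Harish--Chandra's homomorphism to $\mathfrak a_M$.

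For $K\subset G(\A_{\rm f})$ compact open and neat, let $\Sh_K$ be the canonical model and $\Sh_K^*$ its Baily--Borel compactification. An irreducible algebraic representation $\xi$ of $G$ defines a lisse $\Ql$--sheaf on $\Sh_K$. Let ${\rm IC}(\xi)$ be its intermediate extension, placed in degree $0$ on $\Sh_K$. Taking cohomology over $\overline\Q$ and the limit over $K$, we get admissible representations $\Hc^i(\xi)$ and $\IH^i(\xi)$ of $G(\A_{\rm f})$, with a commuting Galois action. For $f\in C_{\rm c}^\infty(G(\A_{\rm f}^p))$ and $m\geq1$, put
$$
\Lef(f,m,\xi)=\sum_i(-1)^i\tr\big(\Phi^m\times f\mathbf 1_{K_p}\mid\IH^i(\xi)\big),
$$
and define $\Lef_{\rm c}(f,m,\xi)$ in the same way with $\Hc^i(\xi)$.

Let $(H,\cH,s)$, or simply $H$, be an elliptic endoscopic datum for $G$. We fix auxiliary data and omit them from the notation. Thus a function on $H$, or on a Levi subgroup, is a function on a $z$--extension with prescribed central character. Rational classes are counted modulo the kernel, and Satake parameters are classes in $\cH\subset{}^LG$. We use the following three functions (\cite[\S7]{K2}, \cite[\S8]{KSZ}).

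The function $f^H$ on $H(\A_{\rm f}^p)$ is a transfer of $f$.

The function $f^H_{p,m}$ is zero if the datum is ramified at $p$. Otherwise it is the twisted transfer of the minuscule spherical function attached to $X$, over the unramified extension of degree $m$ of $E_{\mathfrak p}$. By the twisted fundamental lemma, valid for all $p$ by \cite{LMW,LW}, it is the spherical function with Satake transform
$$
c\mapsto (N\mathfrak p)^{md/2}\tr\big(r(s)\,r(c_{\mathfrak p})^m\big).\leqno{(1)}
$$
Here $r$ is the minuscule representation of $\hat G\rtimes W_E$ attached to $X$, and $c_{\mathfrak p}=c^{[E_{\mathfrak p}:\Q_p]}$. The operators $r(s)$ and $r(c_{\mathfrak p})$ commute. Formula (1) is written for unramified auxiliary data and the normalized transfer factor. In general the function is multiplied by a constant and a character, both independent of $m$. Conventions in the literature differ by inversions of $s$ and of the cocharacter; we follow \cite{KSZ}, and no argument below is sensitive to them.

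The function $f^H_\xi$ is zero unless an elliptic maximal torus of $G_\R$ comes from $H_\R$. In that case the discrete parameters of $H_\R$ lying above the one attached to $\xi$ are indexed by $W_H\backslash W$. The function $f^H_\xi$ is a linear combination of the averaged pseudo--coefficients of these packets, with coefficients independent of $\xi$.

Let $S^H$ be Arthur's stable distribution \cite{A3,MW}. The case of the weighted fundamental lemma that was missing for its construction is proved in \cite{HD}. Let $S^H_{\rm ell}$ be the sum of the stable elliptic semisimple terms. Put
$$
\St(f,m,\xi)=\sum_H\iota(G,H)\,S^H(f^Hf^H_{p,m}f^H_\xi),
$$
and define $\St_{\rm ell}(f,m,\xi)$ in the same way with $S^H_{\rm ell}$. A datum can contribute only if it is unramified wherever $f$ is spherical \cite[7.5]{K1}, so these sums are finite. The main theorem of \cite{KSZ} says that, for given $f$ and $\xi$,
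$$
\Lef_{\rm c}(f,m,\xi)=\St_{\rm ell}(f,m,\xi)\quad\hbox{for all sufficiently large }m.\leqno{(2)}
$$
The hypothesis that $(G,X)$ is of abelian type is used only through (2).

\subsection{The statement}\label{stat}

\begin{theo}
For all $f$, all $\xi$ and all $m\geq1$, we have the equality
$$\Lef(f,m,\xi)=\St(f,m,\xi).$$
\end{theo}

The proof will be completed in \ref{concl}. We put $D=\Lef-\St$.

\subsection{The spectral side}\label{spec}
Fix $f$. Let $v$ be a prime at which $G$ is split and $f=f^v\mathbf 1_{K_v}$ with $K_v$ hyperspecial. We identify the spherical Hecke algebra at $v$ with $\C[\hat T]^W$.

\begin{lem}
For almost all such $v$, there is a $W$--stable compact set $\cU\subset\hat T$ with the following property. As functions of $\varphi\in\C[\hat T]^W$ and $m\geq 1$, both $\Lef(f^v\varphi,m,\xi)$ and $\St(f^v\varphi,m,\xi)$ are finite sums
$$\sum_ja_j\,\varphi(c_j)\,\beta_j^m,\qquad c_j\in\cU,\ \beta_j\in\C^\times.$$
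The set $\cU$ depends on $\xi$ only through its central character.
\end{lem}

\begin{proof}
The Satake parameters of the unitary spherical representations of a given group lie in a compact set. By Zucker's conjecture \cite{Lo,SS} and \cite{BC}, the constituents of $\IH^i(\xi)$ are finite parts of discrete automorphic representations. They are unitary up to a twist determined by the central character of $\xi$. This settles $\Lef$.

For a test function which is cuspidal at the real place, the invariant trace formula reduces to its discrete part \cite[\S3]{A1}. Transfer preserves cuspidality. The recursive definition
$$S^H=I^H-\sum_{H'\neq H}\iota(H,H')\,S^{H'}$$
therefore expresses $\St$ through the discrete parts of finitely many iterated endoscopic groups. Their list can be taken independent of $\xi$, $m$ and $\varphi$, and we take $v$ unramified for all their auxiliary data. By the fundamental lemma \cite{H}, the test functions at $v$ and at $p$ remain spherical, up to a fixed twist at $p$, and their Satake transforms are obtained by restriction. At fixed level and infinitesimal character, each discrete part is a finite combination of characters of automorphic representations which are unitary up to a twist as above. We conclude by \ref{hyp}.(1).
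\end{proof}

\subsection{Action of the adjoint group}\label{adj}
Fix $f$, $m$ and $\xi$.

\begin{lem}
There is a prime $v$ as in \ref{spec} with the following property. For $\varphi$ in the Iwahori--Hecke algebra at $v$,
$$D(f^v\varphi,m,\xi)=\sum_\pi a_\pi\tr\pi(\varphi),$$
where $\pi$ runs over finitely many irreducible representations with Iwahori--fixed vectors, and $a_\pi$ is constant on the orbits of $G_{\rm ad}(\Q_v)$.
\end{lem}

\begin{proof}
We treat $\Lef$ and $\St$ separately. Each will require $v$ to split in some number field.

Fix a maximal $\Q$--torus $T_0$ of $G_{\rm ad}$, and a compact open subgroup $U$ of $T_0(\A_{\rm f})$ which fixes $f\mathbf 1_{K_p}$ by conjugation. Let $T_0(\Q)^+=T_0(\Q)\cap T_0(\R)^\circ$. The group $T_0(\A_{\rm f})/T_0(\Q)^+U$ is finite. If $v$ splits in a large enough ray class field of the splitting field of $T_0$, the image of $T_0(\Q_v)$ in this group is trivial. Each class in $T_0(\Q_v)/T_0(\Z_v)$ then contains an element $\gamma\in T_0(\Q)^+$ which fixes $f^v\mathbf 1_{K_p}$. Conjugation by $\gamma$ is an automorphism of $(G,X)$ preserving the class of $\xi$. So it preserves the class of $\IH^i(\xi)$, with its Galois action. Since $G_{\rm ad}(\Q_v)$ acts on the set of classes $\pi$ through $T_0(\Q_v)/T_0(\Z_v)$, the assertion for $\Lef$ follows.

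For $\St$, the existence of a finite expansion follows from the spectral transfer (\cite[\S6]{A2}, see also \cite[X]{MW}). Conjugation by $G_{\rm ad}(\Q_v)$ multiplies the transfer factor of $H$ by a character \cite[I, 2.7]{MW}. This character is trivial if $H$ is split at $v$. If $H$ is ramified at $v$, it is non--trivial on the units of a split maximal torus of $G_{\rm ad}$ \cite[7.5]{K1}. These units fix the Iwahori--Hecke algebra, so data ramified at $v$ do not contribute. The remaining data belong to a finite set independent of $v$, and we take $v$ splitting all of them.
\end{proof}

\subsection{The result}\label{reg}
We call $f$ {\it regular} if $f=f^{v'}f_{v'}$ for some prime $v'$, with $f_{v'}$ supported on strongly regular semisimple elements.

\begin{prop}
If $D(f,m,\xi)=0$ for all regular $f$, then $D(f,m,\xi)=0$ for all $f$.
\end{prop}

\begin{proof}
Take $v$ and the $a_\pi$ as in \ref{adj}. We must show that $a_\pi=0$ when $\pi$ is $K_v$--spherical. Let $I$ be the Iwahori subgroup and $t$ a regular cocharacter of the split maximal torus. The set $It(v)I$ consists of strongly regular elements. The trace of its characteristic function on $\pi$ is a fixed non--zero multiple of $\sum\chi(t(v))$, where $\chi$ runs over the exponents of the Jacquet module of $\pi$ for the Borel subgroup determined by $t$ \cite{C}. By hypothesis, $\sum a_\pi\pi$ therefore has zero Jacquet module.

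A spherical $\pi$ is a Langlands quotient $J(\tau,|\chi|)$. Here $\chi$ is an unramified character with $|\chi|$ dominant, $L$ is the Levi subgroup determined by $|\chi|$, and $\tau$ is a constituent of the unitary principal series of $L$ defined by $\chi/|\chi|$. For the opposite Borel subgroup, the exponent $\chi$ occurs in each of the quotients $J(\tau',|\chi|)$, where $\tau'$ is such a constituent, and in no other irreducible representation. The $\tau'$ are permuted transitively by the adjoint group, because unitary unramified principal series are irreducible for split groups with connected centre \cite{Ke}. The coefficient of $\chi$ in the Jacquet module of $\sum a_{\pi'}\pi'$ is thus a positive multiple of $a_\pi$.
\end{proof}

From now on $f$ is regular. We choose its transfers at $v'$ with strongly $G$--regular support.

\section{Reduction to the case of a large weight}

\subsection{The hypotheses (continued)}\label{ray}
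Let $\lambda_0$ be the highest weight of $\xi$ and $\rho$ the half--sum of the positive roots. Project $\lambda_0+\rho$ onto the span of the roots, and let $\lambda$ be a positive multiple of this projection which lies in the root lattice. It is regular and dominant. For $n\geq0$, let $\xi_n$ be the representation of highest weight $\lambda_0+n\lambda$. All the $\xi_n$ have the same central character. If $u$ lies in the span of the coroots and $w\in W$, then $\langle w(\lambda_0+n\lambda+\rho),u\rangle$ has the same sign as $\langle w\lambda,u\rangle$, for all $n\geq0$.

\subsection{A lemma on sequences}\label{seq}
In this subsection and in \ref{est}, $|\cdot|$ is the $\ell$--adic absolute value. We say that a sequence $(a_n)_{n\geq0}$ in $\Ql$ is {\it controlled} if there are a compact space $\Omega$, a finite extension $F/\Q_\ell$, a constant $C$, and continuous functions $b_n,c_1,\dots,c_e:\Omega\to F$ such that:
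\begin{itemize}
\item $b_{n+e}+c_1b_{n+e-1}+\dots+c_eb_n=0$ for all $n\geq0$, and $c_e$ has no zero;
\item $|\sum x_na_n|\leq C\sup_\Omega|\sum x_nb_n|$ for every finitely supported sequence $(x_n)$ in $\Ql$.
\end{itemize}
Taking disjoint unions, one sees that controlled sequences form a vector space. It contains $(\beta^n)$ for every $\beta\neq0$.

\begin{lem}
If $(a_n)$ is controlled and $a_n=0$ for all $n\geq n_0$, then $a_0=0$.
\end{lem}

\begin{proof}
Assume $n_0\geq1$. For $\omega\in\Omega$, let $B(\omega)$ be the companion matrix of the recurrence. Then $b_n(\omega)$ is a coordinate of $B(\omega)^n$ applied to a bounded vector. The eigenvalues of the $B(\omega)$ lie in a compact subset of $F'^\times$, for some finite extension $F'/F$. By the ultrametric Weierstrass theorem, the function $z^{-n_0}$ is a uniform limit of polynomials on this set. So there is a polynomial $y\equiv1\bmod z^{n_0}$ with $|y|\leq1/2$ at all the eigenvalues. By Cayley--Hamilton, $y(B(\omega))^k$ tends to $0$ uniformly in $\omega$. Take for $(x_n)$ the coefficients of $y^k$. Then $\sum x_na_n=a_0$, while $\sup_\Omega|\sum x_nb_n|$ tends to $0$ as $k\to\infty$.
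\end{proof}

\subsection{The geometric side}\label{geom}
Let $H$ be a datum with $f^H_\xi\neq0$. For our test functions, the geometric expansion of \cite{A3} reads
$$
S^H(f^Hf^H_{p,m}f^H_{\xi_n})=\sum_Mb_M\sum_\delta S^H_M(\delta,f^H_{\xi_n})\;SO_\delta\big((f^Hf^H_{p,m})_M\big).\leqno{(1)}
$$
Here $M$ runs over the classes of Levi subgroups of $H$ over $\Q$ for which $M/A_M$ has an $\R$--anisotropic maximal torus. The class $\delta$ runs over the strongly regular stable classes in $M(\Q)$ which are elliptic in $M(\R)$. The distribution $S^H_M$ is the stable weighted orbital integral at the real place. The last factor is the normalized stable orbital integral of the constant term, on $M(\A_{\rm f})$. The constant $b_M$ is independent of $\delta$, and the term $M=H$ is $S^H_{\rm ell}$.

Indeed, the condition at $v'$ leaves only strongly regular classes, whose stable coefficients are Tamagawa numbers. Since $f^H_{\xi_n}$ is cuspidal, the splitting and descent formulas put the whole weight at the real place and remove the other pairs $(M,\delta)$. Formula (1) is the regular case of a formula of Kottwitz, see \cite[5.4]{M2} and \cite{Pe}.

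By the product formula, the real component $\mathsf H_M(\delta)$ is determined by the finite components. As $\delta$ is elliptic in $M(\R)$, the classes which contribute to (1) lie in a finite set independent of $n$.

\subsection{The terms at the real place}\label{arch}
Let $M$ be as in \ref{geom}. By a chamber we mean an open chamber of $\mathfrak a_M$ for the roots of $A_M$ in $H$. We regard the elements of $W\lambda$ as characters of the maximal tori of $H$.

\begin{lem}
\begin{enumerate}
\item[(i)] For each $\delta$, the sequence $n\mapsto S^H_M(\delta,f^H_{\xi_n})$ is a linear combination of sequences $(\beta^n)$ with $\beta\neq0$.
\item[(ii)] There is a finite set $\Theta$ of characters of $A_M(\R)^\circ$ with the following property. Let $\Theta_n=\{\theta_0\cdot(w\lambda)^{\pm n}:\theta_0\in\Theta,\ w\in W\}$. For each $n$ and each chamber $\mathcal C$, we have
$$S^H_M(\delta,f^H_{\xi_n})=\sum_{\theta\in\Theta_n}S_{\mathcal C,\theta}(\delta)\quad\hbox{when }\mathsf H_M(\delta)\in\mathcal C.$$
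Here $S_{\mathcal C,\theta}$ is defined on all regular elliptic stable classes of $M(\R)$, and $S_{\mathcal C,\theta}(a\delta)=\theta(a)S_{\mathcal C,\theta}(\delta)$ for $a\in A_M(\R)^\circ$.
\item[(iii)] If $M\neq H$, some coroot $u$ of $H$ is a cocharacter of $A_M$. It satisfies $\langle w\lambda,u\rangle\neq0$ for all $w\in W$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider sequences of discrete series $\pi_n$ whose Harish--Chandra parameter is $\pm w(\lambda_0+n\lambda+\rho)$, up to a central shift independent of $n$. These parameters stay in one Weyl chamber. Let $\mathcal S$ be the span of the corresponding sequences of pseudo--coefficients. Then $(f^H_{\xi_n})\in\mathcal S$.

On the elliptic torus, the orbital integral of a pseudo--coefficient is given by the character of the contragredient. Multiplying by a transfer factor, we see that transfer to an elliptic endoscopic group maps $\mathcal S$ to its analogue. By its recursive definition, $S^H_M(\delta,\cdot)$ is a fixed linear combination of invariant weighted orbital integrals $I^{H'}_M(\gamma,\cdot)$ of such transfers. Here $H'$ is an iterated endoscopic group having $M$ as a Levi subgroup, and $\gamma$ lies in the class $\delta$. On a pseudo--coefficient of $\pi_n$, the integral $I^{H'}_M(\gamma,\cdot)$ is a constant times the normalized character of $\pi_n^\vee$ at $\gamma$ \cite[\S4]{A1}.

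By Harish--Chandra's formula, on each component of the regular set this normalized character is a combination of the exponentials of the Weyl conjugates of the parameter. The coefficients depend on the parameter only through its chamber \cite[ch.~XII]{Kn}. In other words, the normalized character equals $\sum c_{\lambda'}(\gamma)\lambda'(\gamma)^n$, where $\lambda'\in\pm W\lambda$ and $c_{\lambda'}$ is independent of $n$. Each $c_{\lambda'}$ transforms by a character of $A_M(\R)^\circ$ as long as $\mathsf H_M(\gamma)$ stays in a chamber. This gives (i) and (ii).

An elliptic maximal torus of $M_\R$ is not fundamental in $H_\R$, since $H_\R$ has an elliptic maximal torus. So it has a real root. The corresponding coroot $u$ is defined over $\R$, hence takes values in $A_M$. It is also a coroot of $G$, and $\lambda$ is regular. This gives (iii).
\end{proof}

By (i) and \ref{geom}.(1), the sequence $n\mapsto\St(f,m,\xi_n)$ is controlled. We now prove the same for $\Lef$.

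\subsection{Sheaves on the boundary}\label{bound}
We use the description of the boundary in \cite{P1} and \cite[\S3]{P2}. Fix a component $X^+$ of $X$. Let $Q$ be an admissible parabolic subgroup of $G$, possibly $G$ itself, and let $Q(\Q)_+$ be the stabilizer of $X^+$ in $Q(\Q)$. Attached to $Q$ are:
\begin{itemize}
\item a boundary component $X_1^+$ of $X^+$;
\item a normal subgroup $P_1$ of $Q$ containing the unipotent radical $N_Q$;
\item a tower $Y$ of Shimura varieties over $E$ for the group $G_1=P_1/N_Q$.
\end{itemize}
The group $\cQ=P_1(\A_{\rm f})Q(\Q)_+$ acts on $Y$ by $E$--automorphisms. The kernel $\mathcal Z$ of this action is generated by $N_Q(\A_{\rm f})$ and by the elements of $Q(\Q)_+$ acting trivially on $X_1^+$. Its image in $Q/N_Q$ centralizes $G_1$. The stratum of $\Sh^*_K$ attached to $Q$ is
$$
S_{Q,K}=\coprod_{g\in\cQ\backslash G(\A_{\rm f})/K}Y/(\cQ\cap gKg^{-1}).
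$$
The group $\cQ\cap gKg^{-1}$ acts freely modulo $\Gamma_g=\mathcal Z\cap gKg^{-1}$.

An {\it equivariant sheaf} on $S_Q$ will mean a system of lisse sheaves on the $S_{Q,K}$, with a compatible action of $G(\A_{\rm f})$, in which each level is recovered from the deeper ones by taking invariants. Over $\C$, such a sheaf is determined by a representation of $Q(\Q)_+$. This representation is the limit of its stalks at a point of $X_1^+\times\{1\}$.

Let $\mathcal A_Q$ be the category of representations $R$ of $\cQ$ such that:
\begin{itemize}
\item $P_1(\A_{\rm f})$ acts through a direct sum of algebraic representations of $G_1(\Q_\ell)$;
\item $R$ is the union of the spaces $R^{\mathcal Z\cap K}$, and these are finite dimensional.
\end{itemize}
Descent from $Y$ attaches to $R$ an equivariant sheaf $\cF(R)$ over $E$, with stalks $R^{\Gamma_g}$. The functor $\cF$ is exact. Over $\C$, the sheaf $\cF(R)$ corresponds to the restriction of $R$ to $Q(\Q)_+$. Since $P_1(\Q)\cap Q(\Q)_+$ is Zariski dense in $P_1$, we have:
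\begin{enumerate}
\item[(1)] restriction to $Q(\Q)_+$ is fully faithful on $\mathcal A_Q$; its image consists of the representations with the same finiteness property on which $P_1(\Q)\cap Q(\Q)_+$ acts algebraically through $G_1$, and it is stable under subquotients.
\end{enumerate}
Call a $P_1(\A_{\rm f})$--equivariant sheaf on $Y$ {\it standard} if it is attached to a direct sum of algebraic representations of $G_1$. Then:
\begin{enumerate}
\item[(2)] an equivariant sheaf over $E$ whose inverse image on $Y$ is standard is of the form $\cF(R)$.
\end{enumerate}
Indeed, by (1) it becomes isomorphic to some $\cF(R)$ over $\C$. On $Y$ this is an equivariant isomorphism of standard sheaves. So it comes from an isomorphism of algebraic representations, and is defined over $E$. The translates of $Y$ cover the stratum, whence (2).

\begin{lem}
The restriction to $S_Q$ of each cohomology sheaf of ${\rm IC}(\xi)$ has a finite equivariant filtration over $E$ whose quotients are of the form $\cF(R)$.
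\end{lem}

\begin{proof}
By (1), the stated property is stable under subquotients and extensions. The complex ${\rm IC}(\xi)$ is obtained by successive direct images and truncations. We use the functorial triangles of the stratification and induction on the dimension of the support. It then suffices to treat the restriction of $R^ki_*\cF(R)$ to a stratum $S_{Q'}$, where $i$ is the inclusion of $S_Q$ in $\Sh^*$.

Pink's theorem \cite[4.2.1, 4.8, 5.3.1]{P2} says in particular the following. The higher direct images of a standard sheaf, from a tower of Shimura varieties to its Baily--Borel compactification, are standard on each boundary tower, compatibly with the Hecke action.

The branches of $S_Q$ along $Y'$ come from the conjugates $Q''$ of $Q$ whose boundary component has that of $Q'$ in its closure. For such a $Q''$ we have $P_1'\subset P_1''$, and $Y'$ is a boundary tower of $Y''$. The map from the compactification of $Y''$ to $\Sh^*$ is finite at each level, defined over $E$, and equivariant under $P'_1(\A_{\rm f})$ \cite[ch.~7, 12]{P1}. Let $j''$ be the inclusion of $Y''$ in its compactification. Inverse images give an equivariant map over $E$
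$$
R^ki_*\cF(R)|_{Y'}\longrightarrow\prod_{Q''}R^kj''_*\big(\cF(R)|_{Y''}\big)|_{Y'}.
$$
It is injective, because each branch is, at each level, a finite quotient of the corresponding punctured neighbourhood in $Y''$. The factors on the right are standard by Pink's theorem. Each subsheaf of finite rank of the source embeds in finitely many of them. So the source is standard, and (2) applies.\end{proof}

\subsection{A formula in the Grothendieck group}\label{formula}
The strata $X_P$ of the reductive Borel--Serre compactification are indexed by the classes of rational parabolic subgroups $P$. This compactification maps onto $\Sh^*(\C)$, and the map restricts to a fibration $\pi_P:X_P\to S_Q(\C)$ for a unique $Q$, with $P_1\subset P\subset Q$ \cite[\S22]{GHM}. The symmetric space of the Levi quotient $M_P$ is a product $X_1^+\times X_P^{\rm lin}$. The fibres of $\pi_P$ are the spaces $\Gamma_g\backslash Z_P$, where
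$$Z_P=Q(\Q)_+\times^{P(\Q)_+}X_P^{\rm lin}.$$
An algebraic representation $V$ of $M_P$ defines a local system on $X_P$. Its direct image under $R^a\pi_{P!}$ corresponds to the representation
$$
R^a_P(V)=\varinjlim_K\Hc^a\big((\mathcal Z\cap K)\backslash Z_P,V\big).
$$
The rational points of $P_1$ act on it through $V$ only. So it belongs to $\mathcal A_Q$, by \ref{bound}.(1). We put
$$
\mathrm H_P^{i,a}(V)=\varinjlim_K\Hc^i\big(S_{Q,K}\otimes\overline\Q,\cF(R^a_P(V))\big).
$$

Let $W_P$ be the set of Kostant representatives $w$ for $P$ such that $\langle w\lambda,\varpi\rangle>0$ for every fundamental coweight $\varpi$ of $P$. Let $V_{w,n}$ be the representation of $M_P$ of highest weight $w(\lambda_0+n\lambda+\rho)-\rho$.

\begin{prop}
For all $n\geq0$, we have the equality of virtual representations of $G(\A_{\rm f})\times{\rm Gal}(\overline\Q/E)$
$$
\sum_i(-1)^i\,\IH^i(\xi_n)=\sum_P\sum_{w\in W_P}\sum_{i,a}(-1)^{l(w)+i+a}\,\mathrm H^{i,a}_P(V_{w,n}).
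$$
The term $P=G$ is $\sum_i(-1)^i\Hc^i(\xi_n)$.
\end{prop}

\begin{proof}
Over $\C$, the complex ${\rm IC}(\xi_n)$ is canonically the direct image of the upper middle weighted complex of the reductive Borel--Serre compactification \cite[23.2]{GHM}. (One reduces to a $\Q$--simple adjoint group by the K\"unneth formula.) The cohomology of the weighted complex on $X_P$ is a part of $\mathrm H^*(\mathfrak n_P,\xi_n)$ \cite[\S17]{GHM}. It is the part whose central weights, after adding $\rho$, are strictly positive on the fundamental coweights of $P$. By Kostant's theorem and \ref{ray}, this part is $\bigoplus_{w\in W_P}V_{w,n}[-l(w)]$.

We obtain equivariant spectral sequences over $\C$, which start from the $R^a_P(V_{w,n})$ and abut to the cohomology sheaves of ${\rm IC}(\xi_n)$ on $S_Q$. By \ref{bound}.(1), their terms and differentials lie in $\mathcal A_Q$. The abutment thus has two finite filtrations over $\C$: this one, and the one of the lemma of \ref{bound}. They have isomorphic refinements. By \ref{bound}.(1), the refinement of the second is defined over $E$, and its quotients are isomorphic over $E$ to the images under $\cF$ of the quotients of the refinement of the first. It remains to take cohomology with compact support and to sum over $Q$.
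\end{proof}

\subsection{An estimate for traces}\label{est}
Fix $P$ and $w\in W_P$, a neat level $K$, and elements $\gamma\in G(\A_{\rm f})$ and $\tau\in{\rm Gal}(\overline\Q/E)$. Put
$$
a_n(\tau)=\sum_{i,a}(-1)^{i+a}\tr\big(\tau\times[K\gamma K]\mid\mathrm H_P^{i,a}(V_{w,n})^K\big).
$$

\begin{lem}
The sequence $(a_n(\tau))$ is controlled.
\end{lem}

\begin{proof}
Consider the elements of $P(\Q_\ell)$ which are conjugate in $G(\Q_\ell)$ to the $\ell$--component of an element of $K\gamma^{\pm1}K$. By the Iwasawa decomposition, there is a compact set $\Omega\subset M_P(\Q_\ell)$ containing a conjugate of the image of each of them. For $y\in\Omega$ put $b_n(y)=\tr(y\mid V_{w,n})$. By Weyl's character formula, $(b_n(y))$ satisfies the linear recurrence whose characteristic roots are the values, at the semisimple part of $y$, of the conjugates of $w\lambda$ under the Weyl group of $M_P$. Its coefficients are regular functions of $y$, and its constant term is invertible. We shall prove
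$$
\Big|\sum x_na_n(\tau)\Big|\leq\sup_\Omega\Big|\sum x_nb_n\Big|.\leqno{(1)}
$$

Let $g\in G(\A_{\rm f})$ and $q\in\cQ\cap gK\gamma^{\pm1}Kg^{-1}$. We have:
\begin{enumerate}
\item[(2)] there are finitely many $e_j\in\Z$ and $y_j\in\Omega$ such that, for every $V$,
$$\sum_a(-1)^a\tr\big([\Gamma_gq\Gamma_g]\mid R^a_P(V)^{\Gamma_g}\big)=\sum_je_j\tr(y_j\mid V).$$
\end{enumerate}
Indeed, $\Gamma_g\backslash Z_P$ is the interior of a compact manifold with corners, by Borel--Serre. Write $q=p_1\delta$ with $p_1\in P_1(\A_{\rm f})$ and $\delta\in Q(\Q)_+$. The operator is induced by the finite correspondence defined by $\delta$, composed with the action of $p_1$ on the coefficients. On each component, the cellular chains of the universal cover relative to the boundary form a finite free complex over the group ring of the fundamental group. The correspondence is given on these complexes by matrices independent of $V$. Hopf's trace formula then gives an integral combination of traces on $V$ of conjugates, lying in $P$, of elements of $\Gamma_gq^{\pm1}\Gamma_g$. This proves (2).

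Now fix $(x_n)$. Only finitely many sheaves are involved. After choosing lattices and clearing denominators, it is enough to compute modulo an arbitrarily large power of $\ell$. The sheaves are then trivialized by a finite covering in the tower. The stratum, this covering and the Hecke correspondence spread out over almost all places $\mathfrak q$ of $E$. For $k$ large, Fujiwara's theorem \cite{F,V} expresses $a_n({\rm Frob}_{\mathfrak q}^k)$ as the sum, over the fixed points, of the traces on the stalks.

A fixed point is represented by a pair $(y,g)$ with ${\rm Frob}^k_{\mathfrak q}(y)=yq$ in the covering, for some $q$ as in (2). On the stalk $R^{\Gamma_g}$, the correspondence is the action of $q$ followed by the sum over $\Gamma_g/(\Gamma_g\cap q\Gamma_gq^{-1})$. That is, it is $[\Gamma_gq\Gamma_g]$. By (2) and the ultrametric inequality, (1) holds for $\tau={\rm Frob}^k_{\mathfrak q}$, to the chosen precision. By Chebotarev's theorem these elements meet every conjugacy class of every finite quotient of the Galois group. So (1) holds for all $\tau$.
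\end{proof}

\subsection{The result}\label{large}

\begin{prop}
Fix $m$ and a regular $f$. If $D(f,m,\xi_n)=0$ for all large $n$, then $D(f,m,\xi)=0$.
\end{prop}

\begin{proof}
In \ref{formula}, the sets $W_P$ do not depend on $n$. By \ref{est}, applied with $\tau=\Phi^m$, the sequence $n\mapsto\Lef(f,m,\xi_n)$ is controlled. So is $n\mapsto\St(f,m,\xi_n)$, by \ref{arch}. We apply the lemma of \ref{seq} to their difference.
\end{proof}

\section{Reduction to the theorem of Kisin, Shin and Zhu}

We keep the regular function $f$. Choose a prime $v\notin\{p,v'\}$ as in \ref{spec}, at which all the contributing groups $H$ and their $z$--extensions are split. The compact set $\cU$ of \ref{spec} is the same for all the $\xi_n$. A cocharacter $t$ of the split maximal torus of $G$ over $\Q_v$ defines a character $e^t$ of $\hat T$. Absolute values are now complex. Terms written $O(1)$ are independent of $n$.

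\subsection{The boundary terms}\label{bterms}

\begin{lem}
For $n$ large, the linear form $\varphi\mapsto(\Lef-\Lef_{\rm c})(f^v\varphi,m,\xi_n)$ on $\C[\hat T]^W$ is a linear combination of evaluations at the points of a finite subset of $\hat T\smallsetminus\cU$, which is independent of $m$.
\end{lem}

\begin{proof}
By \ref{formula}, it suffices to consider the Satake parameters at $v$ of $\mathrm H^{i,a}_P(V_{w,n})$, for $P\neq G$ and $w\in W_P$. The map $\pi_P$ factors through the finite covering
$$P(\Q)_+\backslash\big(X_1^+\times N_P(\A_{\rm f})\backslash G(\A_{\rm f})/K\big)$$
of $S_{Q,K}(\C)$. Hence $\mathrm H^{i,a}_P(V_{w,n})$ is induced from an admissible representation $\sigma$ of $M_P(\A_{\rm f})$.

Let $u$ be a cocharacter of $A_{M_P}$ which is a positive multiple of a fundamental coweight of $P$. The element $u(v)\in A_{M_P}(\Q)$ acts trivially on the symmetric space of $M_P$. So it acts on $\sigma$ through the central character of $V_{w,n}$. Its components away from $v$ lie in a compact subgroup. Every Satake parameter that occurs therefore has a representative $c$ with
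$$\log|e^u(c)|=\pm n\langle w\lambda,u\rangle\log v+O(1).$$
Since $\langle w\lambda,u\rangle>0$, we have $c\notin\cU$ for $n$ large.
\end{proof}

\subsection{The Levi terms}\label{lterms}
For a cocharacter $t$, put $g_t=\sum_{w\in W}e^{wt}$.

\begin{lem}
For $n$ large, there are $h\in\C[\hat T]^W$ with no zero on $\cU$, and a set $\mathcal T$ of cocharacters containing translates of every finite set, with the following property. For each $t\in\mathcal T$,
$$
\St(f^v\cdot(hg_t),m,\xi_n)=\St_{\rm ell}(f^v\cdot(hg_t),m,\xi_n)\quad\hbox{for all sufficiently large }m.
$$
\end{lem}

\begin{proof}
We show that each term $M\neq H$ of \ref{geom}.(1) vanishes. There are finitely many pairs $(H,M)$. The spherical Hecke algebra of $M$ at $v$ is $\C[\hat T]^{W_M}$. By the fundamental lemma, transfer followed by the constant term is the inclusion of $\C[\hat T]^W$ in this algebra.

Decompose $r$ under the connected Galois--invariant centre of $\hat M$. By \ref{hyp}.(1), we get
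$$(f^H_{p,m})_M=\sum_\nu\phi_{m,\nu},$$
where $\nu$ runs over a finite subset of $\mathfrak a_M$ independent of $m$, and $\mathsf H_M=m\nu$ on the support of $\phi_{m,\nu}$.

Take $u$ as in \ref{arch}(iii); being a coroot, it lifts to the $z$--extension. Let $a=u(v)^k\in A_M(\Q)$. Choose $k\geq1$ so divisible that the finite components of $a$ away from $v$ fix $(f^v)^H_M$ and all the $\phi_{m,\nu}$ by translation. This choice is independent of $m$ and $n$. Translation by the component at $v$ multiplies Satake transforms by a fixed non--zero multiple of $e^{\pm ku}$.

For a chamber $\mathcal C$, a character $\theta\in\Theta_n$, and $\psi\in\C[\hat T]^{W_M}$, consider the finite sum
$$
J_{\mathcal C,\theta,\nu,m}(\psi)=\sum_\delta S_{\mathcal C,\theta}(\delta)\;SO_\delta\big((f^v)^H_M\,\phi_{m,\nu}\,\psi\big).
$$
Here $\delta$ runs over the same classes as in \ref{geom}.(1), with no condition on $\mathsf H_M(\delta)$. The change of variable $\delta\mapsto a\delta$ gives
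$$
J_{\mathcal C,\theta,\nu,m}\big((e^{ku}-c_\theta)\psi\big)=0,\leqno{(1)}
$$
where $c_\theta$ is a fixed non--zero multiple of $\theta(a)^{\pm1}$. By \ref{arch}(iii), we have
$$\big|\log|c_\theta|\big|\geq nk\log v-O(1).$$
Let $h$ be the product of the functions $e^{kwu}-c_\theta$, over all pairs $(H,M)$, all $w\in W$ and all $\theta\in\Theta_n$. It is $W$--invariant, and has no zero on $\cU$ if $n$ is large. By (1),
$$
J_{\mathcal C,\theta,\nu,m}(h\psi)=0\quad\hbox{for all }\mathcal C,\theta,\nu,m\hbox{ and }\psi.\leqno{(2)}
$$

Now fix such an $n$. The function $g_t$ is a sum of functions $g'=\sum_{w\in W_M}e^{wt'}$ with $t'\in Wt$. Suppose that $SO_\delta\big((f^v)^H_M\,\phi_{m,\nu}\,(hg')\big)\neq0$. By the product formula, at the real place
$$
\mathsf H_M(\delta)=-m\nu\pm(\log v)\,t'_M+\epsilon.\leqno{(3)}
$$
Here $t'_M$ is the projection of $t'$ on $\mathfrak a_M$, and $\epsilon$ lies in a bounded set which depends only on $f$ and $h$.

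Let $\mathcal T$ be the set of $t$ such that $(\log v)|\alpha(t'_M)|>\sup|\alpha(\epsilon)|$, for all $(H,M)$, all roots $\alpha$ of $A_M$ in $H$, and all $t'\in Wt$. It is the complement of a bounded neighbourhood of finitely many hyperplanes, so it contains translates of every finite set.

Let $t\in\mathcal T$ and let $m$ be large. The sign of $\alpha$ on the vector (3) is determined by $\nu$ if $\alpha(\nu)\neq0$, and by $t'$ otherwise. So for given $\nu$ and $t'$, all the classes $\delta$ that contribute have $\mathsf H_M(\delta)$ in a single chamber $\mathcal C$. By \ref{arch}(ii), their total contribution to \ref{geom}.(1) is $b_M\sum_\theta J_{\mathcal C,\theta,\nu,m}(hg')$. It is zero by (2).
\end{proof}

\subsection{Conclusion}\label{concl}
Fix $n$ large enough for \ref{bterms} and \ref{lterms}. By \ref{spec} and \ref{bterms}, we can write
$$
D(f^v\varphi,m,\xi_n)=\sum_{c\in\Sigma}a_c(m)\varphi(c),\qquad(\Lef-\Lef_{\rm c})(f^v\varphi,m,\xi_n)=\sum_{c\in\Sigma'}a'_c(m)\varphi(c).
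$$
Here $\Sigma\subset\cU/W$ and $\Sigma'\subset(\hat T\smallsetminus\cU)/W$ are finite sets independent of $m$. Take $\varphi=hg_t$ with $t\in\mathcal T$. For $m$ large, \ref{lterms} and \ref{hyp}.(2) give $\St=\St_{\rm ell}=\Lef_{\rm c}$ for this test function. Hence
$$
\sum_{c\in\Sigma}a_c(m)h(c)g_t(c)=\sum_{c\in\Sigma'}a'_c(m)h(c)g_t(c).\leqno{(1)}
$$

Finitely many distinct characters of a lattice are linearly independent on some finite subset, and hence on each of its translates. So finitely many of the $g_t$, $t\in\mathcal T$, span the space of functions on $\Sigma\sqcup\Sigma'$. For $m$ large, (1) holds for all of them. Since $h$ has no zero on $\cU$, we get $a_c(m)=0$ for all $c\in\Sigma$. Taking $\varphi=1$, we obtain $D(f,m,\xi_n)=0$ for all large $m$.

By \ref{spec}, $D(f,m,\xi_n)$ is a linear combination of sequences $(\beta^m)$ with $\beta\neq0$. So it vanishes for all $m\geq1$. This holds for every large $n$. The proposition of \ref{large} gives $D(f,m,\xi)=0$ for all regular $f$, and the proposition of \ref{reg} removes the condition on $f$.

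The theorem of \ref{stat} is now proved.

\subsection{Zeta functions}\label{cons}
Fix a neat level $K$. For a large enough finite set $S$ of primes, put
$$
\zeta^S(z)=\prod_{\mathfrak p\nmid S}\prod_i\det\big(1-\Phi_{\mathfrak p}(N\mathfrak p)^{-z}\mid\IH^i(\xi)^K\big)^{(-1)^{i+1}}.
$$
For a datum $(H,\cH,s)$, let $\cH_E$ be the part of $\cH$ above $W_E$. The commutator of $r(s)$ with $r(\cH_E)$ is a character of $W_E$. It is locally trivial, hence trivial. So the eigenspaces of $r(s)$ are representations of $\cH_E$.

\begin{corA}
There are an integer $N\geq1$ and finitely many triples $(c_j,r_j,n_j)$, with $n_j\in\Z$, such that
$$\zeta^S(z)^N=\prod_jL^S(z-d/2,c_j,r_j)^{n_j}.$$
Here $c_j$ is the family of Satake parameters of an automorphic representation of an iterated endoscopic group, viewed in the group $\cH_j$ of an elliptic endoscopic datum for $G$. The representation $r_j$ is an eigenspace of $r(s_j)$, and the Euler products are over the places of $E$.
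\end{corA}

\begin{proof}
Apply the theorem at each $p\notin S$, with the unit of the Hecke algebra of level $K^p$. The proof of \ref{spec} writes each $S^H$ as a finite combination of evaluations at such families, with coefficients independent of $\mathfrak p$. By \ref{hyp}.(1), we obtain the identity with $N=1$ and complex exponents $n_j$.

This identity says that, for every $\mathfrak p$ and every $\beta\in\C^\times$, the virtual multiplicity of $(N\mathfrak p)^{d/2}\beta$ as an eigenvalue of $\Phi_{\mathfrak p}$ equals $\sum_jn_je_j$, where $e_j$ is the multiplicity of $\beta$ in $r_j(c_{j,\mathfrak p})$. This is a linear system in the $n_j$ with integer coefficients. It has a complex solution, so it has a rational one.
\end{proof}

For a system $c=(c_p)_{p\notin S}$ of Hecke eigenvalues, let $\IH^i_c$ be its eigenspace in $\IH^i(\xi)^K$, and let $\chi_c=\sum_i(-1)^i\dim\IH^i_c$.

\begin{corB}
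Suppose that $c$ does not agree almost everywhere with the image of a family occurring in the discrete part of $S^H$, for any proper elliptic endoscopic datum $H$. Then for almost all $\mathfrak p$ and all $m\geq1$,
$$
\sum_i(-1)^i\tr\big(\Phi_{\mathfrak p}^m\mid\IH^i_c\big)=\frac{\chi_c}{\dim r}\,(N\mathfrak p)^{md/2}\tr r(c_{\mathfrak p})^m.
$$
\end{corB}

\begin{proof}
Finitely many systems occur at level $K$ on the two sides of the theorem. For almost all $p$, a Hecke operator away from $S\cup\{p\}$ separates $c$ from the others. With this operator only the principal datum contributes, and for it $s=1$. By \ref{hyp}.(1), the formula holds with some constant in place of $\chi_c/\dim r$. Both sides are combinations of sequences $(\beta^m)$, so the equality extends to $m=0$. This determines the constant.
\end{proof}

\end{document}
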